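\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Ga}{\Gamma}
\newcommand{\Alg}{\mathrm{C}^*}
\newcommand{\red}{\mathrm{C}^*_{\mathrm{red}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cd}{cd}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\spx}[1]{\langle#1\rangle}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
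\title[C*-exactness for biautomatic groups]{$\mathrm{C}^*$-exactness and property A for biautomatic groups of finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every biautomatic group of finite rational cohomological dimension has property A, so that its reduced $\Alg$-algebra is exact. In rational cohomological dimension at most two, it is enough that the group be automatic. For these groups, this answers Ozawa's question whether automatic groups are exact. Both statements come from a criterion for property A of graphs of bounded degree.
\end{abstract}
\maketitle

\section{Introduction}
A finitely generated group $\Ga$ is \emph{exact} when $\red(\Ga)$ is an exact $\Alg$-algebra. By \cite{HR00} and \cite{Oza00}, this happens precisely when its Cayley graph has Yu's \emph{property A} \cite{Yu00}. Sako \cite{Sak20} found the corresponding statement for uniform Roe algebras, and Nishikawa \cite{Nis24} showed that a permutation representation generates an exact $\Alg$-algebra if and only if the Schreier graph has property A. These theorems turn exactness into geometry, and leave us with the problem of deciding which graphs have property A. The groups of Gromov \cite{Gro03} and Osajda \cite{Osa20} do not. Sapir \cite{Sap14} showed that a non-exact group can even have a finite two-dimensional classifying space.

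Ozawa asked in \cite{Oza06} whether automatic groups are exact. Property A is known for several classes of non-positively curved groups: hyperbolic groups \cite{Ada94}, groups acting geometrically on CAT(0) cube complexes \cite{CN05}, the ``fit'' systolic groups of Blufstein, Chepoi, Gui, and Osajda \cite{BCGO26}, and, by the recent theorem of Peteranderl and Stadler \cite{PS26}, all CAT(0) groups. An automatic structure offers much less than these geometries do. Its paths stay within a bounded distance when their ends are adjacent, but they need not converge, and no convexity is assumed. We show that the finite automaton can take the place of convexity.

\begin{thmA}[Main Theorem]\label{thm:A}
A group $\Ga$ is exact in each of the following cases.
\begin{enumerate}
\item $\Ga$ is biautomatic and $\cd_\IQ\Ga<\infty$.
\item $\Ga$ is automatic and $\cd_\IQ\Ga\leq2$.
\end{enumerate}
\end{thmA}

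Here $\cd_\IQ$ is the rational cohomological dimension. It is finite as soon as $\Ga$ acts properly on a finite-dimensional contractible CW complex, and torsion is allowed. For instance, case (1) covers all systolic groups \cite{JS06} and all Helly groups \cite{CCGHO}. We do not know an automatic group with $\cd_\IQ\Ga=\infty$. Ozawa's question in full generality is not settled here; see Remark~\ref{rem:open}.

Exactness passes to subgroups, so the theorems of Yu \cite{Yu00} and Higson \cite{Hig00} give the following.

\begin{corA}
Let $\Ga$ be as in Theorem~\ref{thm:A}. Then $\Ga$ embeds coarsely into a Hilbert space and satisfies the coarse Baum--Connes conjecture. For every subgroup of $\Ga$, the Baum--Connes assembly map is injective and the Novikov conjecture holds.
\end{corA}

The group structure plays no role in the main argument. The terms in the next theorem are defined in Section~\ref{sec:prelim}, and Theorem~\ref{thm:A} is deduced from it in Section~\ref{appendix}.

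\begin{thmA}\label{thm:C}
A connected graph $X$ of bounded degree has property A in each of the following cases.
\begin{enumerate}
\item $X$ has a finite-state bicombing and is $m$-dominated for some $m$.
\item $X$ has a finite-state combing and is $2$-dominated.
\end{enumerate}
\end{thmA}

In particular, when such an $X$ is a Schreier graph, the permutation representation on $\ell_2X$ generates an exact $\Alg$-algebra \cite{Nis24}.

The proof has three parts. First, if property A fails, then $X$ carries probability measures which are highly concentrated and yet have very small atoms. We obtain them by minimizing a log-Sobolev functional, as in Rothaus \cite{Rot81}, and applying the Herbst argument \cite{Led01}. Second, the automaton forces a simplex spanned by independent samples from such a measure to avoid any given point with overwhelming probability. Third, in finite dimension some simplices with disjoint vertex sets must meet. This is a variant of the topological Radon theorem \cite{BB79} in its homological form \cite{GPPTW}. Combining such a theorem with random sampling goes back to B\'ar\'any \cite{Bar82}; see also Gromov \cite{Gro10}.

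The last two parts are already visible in dimension one.

\begin{ex}[Expanders in a tree]
Let $X$ be a tree of bounded degree and let $\mu$ be a probability measure on a subset of diameter $\ell\geq2$. Any four points of a tree can be paired so that the two geodesics meet. Hence two independent $\mu$-random geodesics meet with probability at least $1/3$, and some vertex $a$ lies on a random geodesic with probability at least $1/(3\ell+3)$. Whether a geodesic passes through $a$ depends only on the branches at $a$ containing its ends. So there are sets $A,B$ of measure at least a constant times $1/\ell$ such that \emph{every} geodesic from $A$ to $B$ passes through $a$.

Now suppose that $\mu$ is the image of the uniform measure on an expander $V$ under an injective Lipschitz map. Then $\dist(A,B)=O(\log\ell)$, and the same holds for any subset of $A$ with half its measure. Thus half of $A$ lies within $O(\log\ell)$ of $a$, and $\mu$ has an atom of mass $\ell^{-O(1)}$. This is impossible for large $V$, because $\ell=O(\log\abs{V})$.

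In an automatic group, the states of the automaton play the role of the branches at $a$.
\end{ex}

\section{Preliminaries}\label{sec:prelim}
Throughout, $X$ is a connected graph with degrees at most $D\geq2$. We identify it with its vertex set and write $d$ for the graph metric. Note that $\abs{\Ball(x,r)}\leq D^{r+1}$. We put $\IN=\{0,1,2,\dots\}$.

\subsection{Definitions}
\begin{defn}\label{def:combing}
For a map $\gamma:X\times X\times\IN\to X$, call $L(x,y):=\{\gamma(x,y,t)\mid t\in\IN\}$ the \emph{line} from $x$ to $y$. We say that $\gamma$ is a \emph{finite-state combing} if there is an integer $K\geq1$ for which the following hold.
\begin{itemize}
\item[(C1)] $\gamma(x,y,0)=x$, $d(\gamma(x,y,t),\gamma(x,y,t+1))\leq1$, and $\gamma(x,y,t)=y$ for $t\geq K(d(x,y)+1)$.
\item[(C2)] $d(\gamma(x,y,t),\gamma(x,y',t))\leq Kd(y,y')$.
\item[(C3)] For each $a\in X$, the set $\{(x,y)\mid a\in L(x,y)\}$ is a union of at most $K$ \emph{rectangles}, that is, sets of the form $A\times B$.
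\end{itemize}
It is a \emph{finite-state bicombing} if in addition
\begin{itemize}
\item[(C4)] $d(\gamma(x,y,t),\gamma(x',y,t))\leq Kd(x,x')$.
\end{itemize}
We set $\gamma(x,y,\infty):=y$.
\end{defn}

For a set $V$, let $C_*(V)$ be the oriented chain complex over $\IQ$ of the full simplex on $V$, whose simplices are all the non-empty finite subsets. We write $\spx{v_0,\dots,v_k}$ for an oriented simplex, which is zero if a vertex is repeated. The \emph{support} $\supp c\subset V$ of a chain $c$ is the union of the simplices occurring in it. All chain maps are assumed to preserve the augmentation.

\begin{defn}\label{def:dom}
The graph $X$ is \emph{$m$-dominated} if there are a chain map $\theta:C_*(X)\to C_*(X)$, a number $R$, and a function $\rho:\IN\to\IN$ such that
\begin{itemize}
\item $\theta$ vanishes in degrees greater than $m$,
\item the image of $\theta$ lies in the span of the simplices of diameter at most $R$,
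\item if $\diam\sigma\leq r$, then $\supp\theta(\sigma)$ lies in the $\rho(r)$-neighborhood of $\sigma$.
\end{itemize}
\end{defn}

\subsection{Property A}
The only fact about property A that the proof of Theorem~\ref{thm:C} needs is that it follows from uniform local amenability.

\begin{thm}[Elek {\cite[Theorem 1]{Ele21}}]\label{thm:Elek}
If $X$ does not have property A, there is $h>0$ with the following property. For every $s$, there is a non-empty finite set $Y\subset X$ such that each $A\subset Y$ with $\abs{A}\leq s$ is joined to $Y\setminus A$ by at least $h\abs{A}$ edges.
\end{thm}

This gives expansion only for sets of bounded size. We need a statement about large sets, and obtain one by changing the measure.

\begin{prop}\label{prop:measure}
Suppose that $X$ does not have property A, and let $0<\ve<1$. Then there are arbitrarily large real numbers $n$ for which some finitely supported probability measure $\mu$ on $X$ satisfies the following.
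\begin{itemize}
\item[(M1)] $\mu(x)\leq\exp(-n^{1-\ve})$ for all $x\in X$.
\item[(M2)] $\sum_x\mu(x)d(o,x)\leq2n$ for some $o\in X$.
\item[(M3)] $\mu(A)\mu(B)\leq\exp(-r^2/(8n))$ if $\dist(A,B)\geq r$ and $0<r\leq n$.
\item[(M4)] $\mu(U)\leq16n^2\mu(Z)$ if $\mu(U)\leq3/4$ and all neighbors of points of $U$ lie in $U\cup Z$.
\end{itemize}
\end{prop}

\begin{proof}
Take $h$ from Theorem~\ref{thm:Elek}, and put $\delta:=\ve/4$ and $c:=h^2/(32D^2)$. Let $n_j:=2^jn_0$, where $n_0\geq1$ is any number so large that $\sum_{j\geq1}n_j^{-\delta}<c$. Take $Y$ from Theorem~\ref{thm:Elek} for $s:=2e^{2n_0}$. Below, $\sum_{x\sim y}$ runs over the unoriented edges with both ends in $Y$. For a non-negative unit vector $\xi\in\ell_2Y$, put
\[
E(\xi):=\frac1D\sum_{x\sim y}(\xi(x)-\xi(y))^2,\qquad H(\xi):=-\sum_x\xi(x)^2\log\xi(x)^2,
\]
and let $W(n)$ be the minimum of $E+H/n$ over all such vectors. A point mass shows that $W(n)\leq1$, so every minimizer has $H\leq n$. The constant vector shows that $W(n)\to0$ as $n\to\infty$.

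\smallskip
\emph{Step 1: choice of $n$.} Let $\xi$ be a minimizer for $n_0$. Since $H(\xi)\leq n_0$, Markov's inequality shows that the set $\{\xi^2\geq2/s\}$ has $\xi^2$-mass at least $1/2$. Thus $\eta:=(\xi^2-1/s)_+$ has sum at least $1/4$, and its support has at most $s$ points. Applying Theorem~\ref{thm:Elek} to the sets $\{\eta>t\}$ and integrating over $t>0$, we get
\[
\frac h4\leq\sum_{x\sim y}\abs{\eta(x)-\eta(y)}\leq\sum_{x\sim y}\abs{\xi(x)^2-\xi(y)^2}\leq D\sqrt{2E(\xi)},
\]
where the last step is the Cauchy--Schwarz inequality. Hence $W(n_0)\geq c$.

Let $\xi_j$ be a minimizer for $n_j$. Using it as a competitor for $n_{j-1}$ gives $W(n_{j-1})\leq W(n_j)+H(\xi_j)/n_j$. So $c\leq\sum_{j\geq1}H(\xi_j)/n_j$. By the choice of $n_0$, there is $j\geq1$ such that $n:=n_j$ and $\xi:=\xi_j$ satisfy
\begin{equation}\label{eq:entropy}
n^{1-\delta}\leq H(\xi)\leq n.
\end{equation}
We show that $\mu:=\xi^2$ works when $n_0$ is large enough.

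\smallskip
\emph{Step 2: a log-Sobolev inequality.} Let $\Delta$ be the self-adjoint operator on $\ell_2Y$ with quadratic form $E$. On the support of $\xi$, the Lagrange condition reads
\[
\Delta\xi-\tfrac1n\,\xi\log\mu=W(n)\xi,
\]
the multiplier being found by pairing with $\xi$. Let $f\geq0$ satisfy $\sum\mu f^2=1$. Expanding the squares and the logarithm, one has
\begin{align*}
E(f\xi)&=\frac1D\sum_{x\sim y}\xi(x)\xi(y)(f(x)-f(y))^2+\sum f^2\xi\,\Delta\xi,\\
H(f\xi)&=-\sum\mu f^2\log f^2-\sum\mu f^2\log\mu.
\end{align*}
Therefore the inequality $E(f\xi)+H(f\xi)/n\geq W(n)$ becomes
\begin{equation}\label{eq:LSI}
\sum\mu f^2\log f^2\leq\frac nD\sum_{x\sim y}\xi(x)\xi(y)(f(x)-f(y))^2.
\end{equation}
For $U,Z$ as in (M4) with $\mu(U)>0$, take $f=\mu(U)^{-1/2}1_U$. Only edges from $U$ to $Z$ contribute, and the Cauchy--Schwarz inequality gives
\[
\tfrac14\leq\log(1/\mu(U))\leq n\sqrt{\mu(Z)/\mu(U)}.
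\]
This is (M4).

\smallskip
\emph{Step 3: concentration.} Let $g$ be a real $1$-Lipschitz function on $X$ and put $\Lambda(\lambda):=\log\sum\mu e^{\lambda g}$. For $0<\lambda\leq1$, apply \eqref{eq:LSI} with $f^2=e^{\lambda g-\Lambda(\lambda)}$. On each edge,
\[
(f(x)-f(y))^2\leq4\sinh^2(\lambda/4)f(x)f(y)\leq\lambda^2f(x)f(y),
\]
and $\sum_{x\sim y}(f\xi)(x)(f\xi)(y)\leq D/2$. So $\lambda\Lambda'(\lambda)-\Lambda(\lambda)\leq n\lambda^2$, that is, $(\Lambda(\lambda)/\lambda)'\leq n$. Integration yields
\begin{equation}\label{eq:Herbst}
\log\sum\mu e^{\lambda g}\leq\lambda\sum\mu g+n\lambda^2\qquad(0<\lambda\leq1).
\end{equation}
Using this for $g=\pm\dist(\cdot,A)$, we get $\mu(A)\mu(B)e^{\lambda r}\leq e^{2n\lambda^2}$. The choice $\lambda=r/(4n)$ proves (M3).

\smallskip
\emph{Step 4: atoms.} Let $o$ be a point of maximal mass. Put $u:=-\log\mu(o)$ and $\bar r:=\sum_x\mu(x)d(o,x)$. Then $u\leq H(\xi)\leq n$. Keeping only the term at $o$ in \eqref{eq:Herbst} for $g=-d(o,\cdot)$, we obtain
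\begin{equation}\label{eq:atom}
\lambda\bar r\leq u+n\lambda^2\qquad(0<\lambda\leq1).
\end{equation}
The case $\lambda=1$ gives (M2). Since $\sum_x(2D)^{-d(o,x)}\leq2$, Jensen's inequality gives $H(\xi)\leq\bar r\log(2D)+\log2$. Combine this with \eqref{eq:entropy} and take $\lambda=n^{-2\delta}$ in \eqref{eq:atom}. The result is
\[
u\geq\frac{n^{1-3\delta}-\log2}{\log(2D)}-n^{1-4\delta}\geq n^{1-4\delta}
\]
for large $n$, which is (M1).
\end{proof}

\subsection{A Radon lemma}
Write $[N]:=\{1,\dots,N\}$, and call its non-empty subsets \emph{faces}. We orient faces by the increasing order.

\begin{lem}\label{lem:Radon}
Let $N>(m+1)D^{R+1}$. Let $\vp:C_*([N])\to C_*(X)$ be a chain map which vanishes in degrees greater than $m$ and takes values in the span of the simplices of diameter at most $R$. Then there are disjoint faces $\sigma,\tau$ of dimension at most $m$ with $\supp\vp(\sigma)\cap\supp\vp(\tau)\neq\emptyset$.
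\end{lem}

\begin{proof}
Suppose not. For $z\in X$, choose a face $\sigma_z$ with $z\in\supp\vp(\sigma_z)$, and put $\sigma_z:=\emptyset$ if there is none. Then $\abs{\sigma_z}\leq m+1$, and every face $\sigma$ with $z\in\supp\vp(\sigma)$ meets $\sigma_z$.

Let $P$ be the simplicial complex of the subsets of $X$ of diameter at most $R$. For a simplex $\alpha$ of $P$, put
\[
V(\alpha):=[N]\setminus\bigcup\{\sigma_z\mid\alpha\subset\Ball(z,R)\}.
\]
This set is non-empty by the choice of $N$, and $V(\alpha')\subset V(\alpha)$ for $\alpha'\subset\alpha$. By the acyclic carrier theorem \cite[\S13]{Mun84}, there is a chain map $\psi$ from the rational chain complex of $P$ to $C_*([N])$ with $\psi(\alpha)\in C_*(V(\alpha))$.

Let $\alpha$ occur in $\vp(\sigma)$ and pick $z\in\alpha$. Then $\sigma$ meets $\sigma_z$, whereas $V(\alpha)$ does not. So $\sigma$ does not occur in $\psi(\alpha)$. Consequently $\psi\vp$ has zero diagonal in every degree. But the Hopf trace formula \cite[\S22]{Mun84} says that the alternating sum of its traces is $1$.
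\end{proof}

\section{Proof of Main Theorem}
In this section we prove Theorem~\ref{thm:C}. We shall span simplices on random points and show that they contradict Lemma~\ref{lem:Radon}.

\subsection{Notations}
Fix a finite-state combing $\gamma$ with constant $K$, and fix $m\geq1$, $\theta$, $R$, $\rho$ as in Definition~\ref{def:dom}. Fix an integer $N>(m+1)D^{R+1}$ and put $\ve:=5^{-m}/2$. None of these depends on $n$.

Assume that $X$ does not have property A, and take $n$, $\mu$, $o$ from Proposition~\ref{prop:measure}, with $n$ large. By (M2), $N$ independent samples from $\mu$ all lie in $\Ball(o,n^2)$ with probability at least $1-2N/n$.

A random point $w$ of $X$ is called \emph{$\delta$-diffuse} if $\IP(w=a)\leq\exp(-n^{1-\delta})$ for every $a\in X$. Thus a sample from $\mu$ is $\ve$-diffuse. The next lemma is the key use of (C3).

\begin{lem}\label{lem:key}
Fix $M\geq1$ and $0<\delta<1/5$. The following holds when $n$ is large enough in terms of $D,K,M,\delta$. Let $F:X\to X$ be a random $M$-Lipschitz map with finitely many possible values, and let $y,z$ have law $\mu$, with $F,y,z$ independent. If $F(y)$ is $\delta$-diffuse, then
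\[
\IP\big(a\in L(F(y),F(z))\big)\leq\exp(-n^{1-5\delta})\qquad\text{for every }a\in X.
\]
\end{lem}

\begin{proof}
Put $r:=n^{1-2\delta}\in[1,n]$, and condition on $F$. For one of the rectangles $A\times B$ given by (C3) at $a$, set
\[
A':=F^{-1}\big(A\setminus\Ball(a,2Kr)\big),\qquad B':=F^{-1}(B).
\]
For \emph{any} $u\in A'$ and $v\in B'$, the line from $F(u)$ to $F(v)$ passes through $a$. So (C1) gives
\[
2Kr<d(F(u),a)\leq K\big(d(F(u),F(v))+1\big)\leq K\big(Md(u,v)+1\big).
\]
Hence $\dist(A',B')\geq r/M$, and $\mu(A')\mu(B')\leq\exp(-r^2/(8M^2n))$ by (M3). Sum over the rectangles and average over $F$. The probability in question is then at most
\begin{align*}
&\IP\big(d(F(y),a)\leq2Kr\big)+K\exp\big(-r^2/(8M^2n)\big)\\
&\qquad\leq D^{2Kr+1}\exp(-n^{1-\delta})+K\exp\big(-n^{1-4\delta}/(8M^2)\big).
\end{align*}
This is at most $\exp(-n^{1-5\delta})$ for large $n$.
\end{proof}

\subsection{Proof for bicombings}
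Here we assume (C4) as well. We parametrize simplices so that each new line joins two conditionally independent copies of one random point, as Lemma~\ref{lem:key} requires. Put $S(x_0):=x_0$. For $k\geq1$ and $t=(t',t_k)\in(\IN\cup\{\infty\})^k$, put
\begin{multline*}
S(x_0,\dots,x_k;t):=\\
\gamma\big(S(x_0,\dots,x_{k-2},x_{k-1};t'),\ S(x_0,\dots,x_{k-2},x_k;t'),\ t_k\big).
\end{multline*}
In particular, $S(x_0,x_1;t)=\gamma(x_0,x_1,t)$. Let $\Sigma(x_0,\dots,x_k)$ be the set of these points as $t$ varies. Induction on $k$, using (C2) and then (C1), shows the following.
\begin{itemize}
\item[(S1)] $S(x_0,\dots,x_k;t)$ is $K^k$-Lipschitz as a function of $x_k$.
\item[(S2)] If an integer $T$ is at least $K^k(\diam\{x_0,\dots,x_k\}+1)$, then replacing each $t_i$ by $\min(t_i,T)$ does not change $S(x_0,\dots,x_k;t)$.
\end{itemize}
For $x\in X^N$ and a face $\sigma=\{i_0<\dots<i_k\}$, write $x_\sigma:=(x_{i_0},\dots,x_{i_k})$.

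\begin{lem}\label{lem:meet}
There is a constant $\rho_0$ such that, for every $x\in X^N$, some disjoint faces $\sigma,\tau$ of dimension at most $m$ satisfy $\dist(\Sigma(x_\sigma),\Sigma(x_\tau))\leq\rho_0$.
\end{lem}

\begin{proof}
We define a map $f(x_0,\dots,x_k;\cdot)$ from the standard geometric $k$-simplex to $\Sigma(x_0,\dots,x_k)$. For $k=0$ its value is $x_0$. For $k\geq1$ and barycentric coordinates $p=(p_0,\dots,p_k)$, put $p':=(p_0,\dots,p_{k-2},p_{k-1}+p_k)$ and
\begin{gather*}
u(p):=f(x_0,\dots,x_{k-2},x_{k-1};p'),\qquad v(p):=f(x_0,\dots,x_{k-2},x_k;p'),\\
f(x_0,\dots,x_k;p):=\gamma\big(u(p),v(p),\lfloor p_k/p_{k-1}\rfloor\big).
\end{gather*}
Here $0/0:=0$, and $p_k/0:=\infty$ for $p_k>0$.

First, if $p_i=0$, then deleting $x_i$ and $p_i$ does not change the value of $f$. This is immediate for $i=k$, and for $i=k-1$ when $p_k>0$. If $p_{k-1}=p_k=0$, then $u(p)=v(p)$ by induction, and this point is the value of $f$. For $i\leq k-2$, apply the induction hypothesis to $u(p)$ and $v(p)$.

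Second, put $r_0:=0$ and $r_k:=3K(r_{k-1}+1)$. We claim that every $p$ has a neighborhood on which $f$ stays within $r_k$ of its value at $p$. By induction, $u$ and $v$ move by at most $r_{k-1}$ near $p$. There are three cases.
\begin{itemize}
\item If $p_{k-1}>0$, the time parameter changes by at most $1$ near $p$. By (C1), (C2), and (C4), $f$ moves by at most $2Kr_{k-1}+1$.
\item If $p_{k-1}=0<p_k$, the time parameter tends to infinity at $p$ while $d(u,v)$ stays bounded. So $f=v$ near $p$.
\item If $p_{k-1}=p_k=0$, then $u$, $v$, and $f$ agree at $p$, so $d(u,v)\leq2r_{k-1}$ near $p$. By (C1), $f$ moves by at most $r_{k-1}+K(2r_{k-1}+1)$.
\end{itemize}
This proves the claim.

Now take the map $f$ associated with $x\in X^N$. By the first observation, it sends each face $\sigma$ into $\Sigma(x_\sigma)$. By the second one and compactness, there is an iterated barycentric subdivision in which the image of every simplex has diameter at most $2r_{N-1}$. Compose the subdivision chain map with the chain map induced by $f$ on the new vertices. We get $\vp':C_*([N])\to C_*(X)$ such that $\vp'(\sigma)$ is a combination of simplices of diameter at most $2r_{N-1}$ contained in $\Sigma(x_\sigma)$.

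Lemma~\ref{lem:Radon} applies to $\vp:=\theta\vp'$. Since $\supp\vp(\sigma)$ lies within $\rho(2r_{N-1})$ of $\Sigma(x_\sigma)$, we may take $\rho_0:=2\rho(2r_{N-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C} (1)]
Let $k\leq m$ and let $y_0,\dots,y_k$ be independent with law $\mu$. We claim that $S(y_0,\dots,y_k;t)$ is $5^k\ve$-diffuse for every $t$, when $n$ is large. For $k=0$ this is (M1). For $k\geq1$, apply Lemma~\ref{lem:key} to
\[
F:=S(y_0,\dots,y_{k-2},\,\cdot\,;t'),\qquad y:=y_{k-1},\qquad z:=y_k.
\]
Its hypotheses hold with $M=K^{k-1}$ by (S1), and with $\delta=5^{k-1}\ve\leq1/10$ by induction. The required size of $n$ does not depend on $t$. This proves the claim. In particular, all these points are $\frac12$-diffuse.

Now let $x_1,\dots,x_N$ be independent with law $\mu$, and put $T:=\lceil K^m(2n^2+1)\rceil$. If $\sigma,\tau$ are disjoint faces of dimension at most $m$, then $S(x_\sigma;t)$ and $S(x_\tau;s)$ are independent for fixed $t,s$. Therefore
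\[
\IP\big(d(S(x_\sigma;t),S(x_\tau;s))\leq\rho_0\big)\leq D^{\rho_0+1}e^{-\sqrt n}.
\]
By Lemma~\ref{lem:meet} and (S2), either some $x_i$ lies outside $\Ball(o,n^2)$, or one of these events occurs with all entries of $t$ and $s$ at most $T$. Thus
\[
1\leq\frac{2N}n+4^N(T+1)^{2m}D^{\rho_0+1}e^{-\sqrt n},
\]
which is false for large $n$.
\end{proof}

\subsection{Proof in dimension two}
We now drop (C4) and assume $m=2$. The gain is that fillings become unique. For a $1$-cycle $z\in C_1(X)$, choose $w$ with $\partial w=z$ and put $\Phi(z):=\theta(w)$. Two choices of $w$ differ by a boundary $\partial b$, and $\theta\partial b=\partial\theta b=0$. So $\Phi$ is well defined and linear, and $\partial\Phi(z)=\theta(z)$. Put
\begin{gather*}
\ell(x,y):=\sum_{t\in\IN}\spx{\gamma(x,y,t),\gamma(x,y,t+1)},\\
\omega(x):=\theta\spx{x},\qquad\omega(x,y):=\theta\ell(x,y),\\
\omega(x,y,z):=\Phi\big(\ell(y,z)-\ell(x,z)+\ell(x,y)\big).
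\end{gather*}
For $x\in X^N$, set $\vp(\sigma):=\omega(x_\sigma)$ in degrees at most $2$ and $\vp:=0$ in higher degrees. This is a chain map; in degree $3$ this follows from the linearity of $\Phi$. By Lemma~\ref{lem:Radon}, for every $x\in X^N$ there are disjoint faces $\sigma,\tau$ of dimension at most $2$ with
\begin{equation}\label{eq:meet2}
\supp\omega(x_\sigma)\cap\supp\omega(x_\tau)\neq\emptyset.
\end{equation}

Let $\rho_1:=\rho(K+1)$. The supports of $\omega(x)$ and $\omega(x,y)$ lie within $\rho_1$ of $L(x,x)$ and $L(x,y)$, respectively. For triangles we have a choice of estimates.

\begin{lem}\label{lem:walk}
Let $y=y_0,y_1,\dots,y_l=z$ be any sequence with $d(y_j,y_{j+1})\leq1$. Then $\supp\omega(x,y,z)$ lies within $\rho_1$ of $\bigcup_j\big(L(x,y_j)\cup L(y,y_j)\big)$.
\end{lem}

\begin{proof}
For $b\in\{x,y\}$ and $j<l$, consider the cycle
\[
e_j(b):=\ell(b,y_j)+\spx{y_j,y_{j+1}}-\ell(b,y_{j+1}).
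\]
With $u_t:=\gamma(b,y_j,t)$ and $v_t:=\gamma(b,y_{j+1},t)$, it is the boundary of the finite sum
\[
\sum_t\big(\spx{u_t,u_{t+1},v_{t+1}}+\spx{u_t,v_{t+1},v_t}\big).
\]
These triangles have diameter at most $K+1$ by (C1) and (C2). So $\supp\Phi(e_j(b))$ lies within $\rho_1$ of $L(b,y_j)\cup L(b,y_{j+1})$. Coning from $y$ shows in the same way that $\supp\Phi(\ell(y,y))$ lies within $\rho_1$ of $L(y,y_0)$. It remains to note that
\[
\ell(y,z)-\ell(x,z)+\ell(x,y)=\ell(y,y)+\sum_{j<l}\big(e_j(x)-e_j(y)\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C} (2)]
Fix $a\in X$. Consider the rectangles given by (C3) at the points of $\Ball(a,\rho_1)$; there are at most $K':=KD^{\rho_1+1}$ of them. By Lemma~\ref{lem:key} for the identity map, each such rectangle $A\times B$ has $\mu(A)\mu(B)\leq e^{-\sqrt n}$. Choose a side of smaller measure from each rectangle, and let $Z$ be the union of the chosen sides. Then
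\[
\mu(Z)\leq K'e^{-\sqrt n/2},\qquad L(x,y)\cap\Ball(a,\rho_1)=\emptyset\quad\text{for }x,y\notin Z.
\]

Take $n$ so large that $16n^2K'e^{-\sqrt n/2}<1/4$. By (M4), no union of connected components of $X\setminus Z$ has measure in $[1/4,3/4]$. Adding the components one at a time, we see that some component $G$ has $\mu(G)>1/2$. Applying (M4) to the union of the others gives $\mu(X\setminus G)\leq(16n^2+1)\mu(Z)$.

If $x,y,z\in G$, then $a$ is not in the support of $\omega(x)$ or $\omega(x,y)$. Nor is it in the support of $\omega(x,y,z)$, by Lemma~\ref{lem:walk} for a path from $y$ to $z$ inside $G$. Hence, for independent $x_1,\dots,x_N$ with law $\mu$, every face $\sigma$ of dimension at most $2$, and every $a\in X$,
\[
\IP\big(a\in\supp\omega(x_\sigma)\big)\leq p_n:=3(16n^2+1)K'e^{-\sqrt n/2}.
\]

If the entries of $x_\tau$ lie in $\Ball(o,n^2)$, then $\abs{\supp\omega(x_\tau)}\leq Cn^4$ for a constant $C$ independent of $n$. This follows from (C1) and Lemma~\ref{lem:walk}, this time with the path $\gamma(y,z,\cdot)$. For disjoint $\sigma,\tau$, the tuples $x_\sigma$ and $x_\tau$ are independent. Conditioning on $x_\tau$ in \eqref{eq:meet2} therefore gives
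\[
1\leq\frac{2N}n+4^NCn^4p_n,
\]
which is false for large $n$.
\end{proof}

\begin{rem}\label{rem:open}
Two cases of Ozawa's question are not reached by this proof: automatic groups which are not biautomatic and have $\cd_\IQ\Ga\geq3$, and biautomatic groups with $\cd_\IQ\Ga=\infty$, if any exist. Condition (C4) is used only in Lemma~\ref{lem:meet}, where the initial point of a line moves with the parameter. The bound on the dimension is needed for Lemma~\ref{lem:Radon}.
\end{rem}

\section{Appendix}\label{appendix}
Here we check that the Cayley graphs of the groups in Theorem~\ref{thm:A} satisfy the hypotheses of Theorem~\ref{thm:C}.

Let $\Ga$ have a finite symmetric generating set $\mathcal A$. Let $X$ be the Cayley graph with edges $\{x,xs\}$, $s\in\mathcal A$, on which $\Ga$ acts from the left. For a word $w$ over $\mathcal A$, let $w(t)\in\Ga$ be the element represented by its first $t$ letters, or by all of $w$ if $t$ exceeds its length.

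We use the following standard description \cite[\S\S2.3 and 2.5]{ECHLPT}. If $\Ga$ is \emph{automatic}, there are a constant $k$ and a language $\cL$ over $\mathcal A$, accepted by a finite deterministic automaton, such that
\begin{itemize}
\item each $g\in\Ga$ is represented by exactly one word $w_g\in\cL$,
\item the length of $w_g$ is at most $k(d(1,g)+1)$,
\item $d(w_g(t),w_{gs}(t))\leq k$ for all $g\in\Ga$, $s\in\mathcal A$, $t\in\IN$.
\end{itemize}
If $\Ga$ is \emph{biautomatic}, one can also require $d(sw_g(t),w_{sg}(t))\leq k$.

\begin{lem}\label{lem:auto}
If $\Ga$ is automatic, then $X$ has a finite-state combing. If $\Ga$ is biautomatic, then $X$ has a finite-state bicombing.
\end{lem}

\begin{proof}
Put $\gamma(x,y,t):=x\,w_{x^{-1}y}(t)$. The length bound gives (C1). The two distance bounds give (C2) and, in the biautomatic case, (C4): first for adjacent points, and then in general by the triangle inequality.

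Condition (C3) is the usual cut-and-paste property of automata. Fix $a\in\Ga$. For a state $q$, let $A_q$ be the set of $x$ such that $x^{-1}a$ is represented by a word leading from the initial state to $q$. Let $B_q$ be the set of $y$ such that $a^{-1}y$ is represented by a word leading from $q$ to an accepting state. If $a\in L(x,y)$, cutting $w_{x^{-1}y}$ at a visit to $a$ shows that $(x,y)\in A_q\times B_q$ for some $q$. Conversely, let $(x,y)\in A_q\times B_q$. The concatenation of the two words is accepted and represents $x^{-1}y$. It is therefore $w_{x^{-1}y}$, and $a\in L(x,y)$.
\end{proof}

\begin{lem}\label{lem:dim}
If $\Ga$ is automatic and $\cd_\IQ\Ga\leq m$, then $X$ is $m$-dominated.
\end{lem}

\begin{proof}
Automatic groups are of type $\mathrm{FP}_\infty$ \cite{Alo92}. Since $\cd_\IQ\Ga\leq m$, truncation gives a resolution $P_*$ of $\IQ$ by finitely generated projective $\IQ\Ga$-modules with $P_k=0$ for $k>m$; see \cite[Chapter VIII]{Bro82}. The complex $C_*(\Ga)$ is also a projective resolution of $\IQ$, because antisymmetrization makes $C_k(\Ga)$ a direct summand of the free module $\IQ[\Ga^{k+1}]$. So there are equivariant chain maps $C_*(\Ga)\to P_*\to C_*(\Ga)$. Let $\theta$ be their composition.

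Clearly $\theta$ vanishes in degrees greater than $m$. The image of $P_*$ is spanned by the translates of finitely many chains, which gives $R$. For each $r$, the simplices of diameter at most $r$ form finitely many $\Ga$-orbits, so equivariance gives $\rho(r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemmas~\ref{lem:auto} and~\ref{lem:dim}, the corresponding case of Theorem~\ref{thm:C} applies to the Cayley graph of $\Ga$. So this graph has property A, and $\red(\Ga)$ is exact by \cite{HR00} and \cite{Oza00}.
\end{proof}

\end{document}
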